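\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gl}{\mathfrak{l}}
\newcommand{\gf}{\mathfrak{f}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\sz}{sz}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{pro}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
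\newtheorem{cor}[dfn]{Corollary}

\begin{document}

\title{Congruences at varying primes and the non-vanishing\\ of almost all twisted central values in arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be an imaginary quadratic field and $\pi$ a regular algebraic cuspidal representation of $\GL_n$ over a finite extension of $K$, normalized to be unitary. For every large $k$ of the critical parity we prove that $L(\frac12,\pi\otimes\xi)\neq0$ for $100\%$ of the Hecke characters $\xi$ of $K$ with $\xi_\infty(z)=(z/|z|)^k$, ordered by conductor. There is no restriction on $n$ and no self-duality or ordinarity hypothesis. We prove the same for the Dirichlet twists of symplectic cohomological representations of $\GL_{2n}$ over $\Q$, under a condition on the weight and on the ordinary primes. By a recent result on Ramanujan's function this covers all odd symmetric powers of $\Delta$. The proofs compare a central value with a non-central one modulo a prime dividing the conductor, and let that prime vary.
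\end{abstract}

\smallskip{Automorphic $L$-functions; non-vanishing; CM points.}

\section*{Introduction}

Let $\pi_K$ be the base change to an imaginary quadratic field $K$ of the representation generated by a newform $f$ of weight $2\kappa$, and let $\xi_r$, $r\geq0$, be a Hecke character with $\xi_{r,\infty}(z)=(z/\bar z)^{\kappa+r}$. In \cite{Mo} Mori obtains the square roots of the values $L(\frac12,\pi_K\otimes\xi_r\psi)$ from the expansions of $f$ at CM points and interpolates them at a split prime $p$. He suggests that many of them should be non-zero when $r$ is fixed and the ring class character $\psi$ varies, and leaves a quantitative statement open. This is a case of a general problem: for a cuspidal representation $\Pi$ of $\GL_n$, how often is $L(\frac12,\Pi\otimes\psi)\neq0$ as $\psi$ runs over the characters of finite order?

The goal of this paper is to show that the answer is ``almost always'' for two large classes of representations of unbounded degree, the first of which contains $\pi_K\otimes\xi_r$. We use the congruences behind $p$-adic interpolation only modulo $p$, but for all $p$ at once. Write $\psi=\psi'\psi_p$, where $\psi_p$ is the component at a prime that divides the conductor once. For a suitable embedding of $\Qb$ in $\C_p$, the character $\psi_p$ is usually a small power of the Teichm\"uller character. The central value is then congruent to an algebraic integer $\cA$ that depends on $\psi'$ and on the exponent, but not on $p$. This integer is non-zero, since it comes from an absolutely convergent Euler product, and its height is logarithmic in the conductor of $\psi'$. So few primes divide it.

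Let $F\supseteq K$ be a number field and $\Sigma$ the set of its complex embeddings extending a fixed inclusion $K\subset\C$. Call a unitary cuspidal representation $\Pi$ of $\GL_n(\A_F)$ \emph{positive} if its Langlands parameter at each $\sigma\in\Sigma$ is
$$
z\mapsto\bigoplus_{i=1}^n(z/|z|)^{k_{\sigma,i}},\qquad k_{\sigma,1}>\dots>k_{\sigma,n}>0\ \text{ odd integers},
$$
and write $\min_\sigma k_{\sigma,n}=2r+1$. When cuspidal, $\pi_K\otimes\xi_r$ is positive, with the same $r$. By Clozel's purity lemma \cite{Cl}, the unitary normalization of \emph{any} regular algebraic cuspidal representation of $\GL_n(\A_F)$ becomes positive after a twist by a character of $K$ of infinity type $(z/|z|)^k$, for all large $k$ of one parity. Our main results are the following.

\begin{thm}\label{th:main}
Let $\Pi$ be positive.
\begin{enumerate}
\item Among the $\asymp X^2$ Hecke characters $\psi$ of $K$ of finite order whose conductor has norm at most $X$, only $O(X^2e^{-\frac15\sqrt{\log X}})$ satisfy $L(\frac12,\Pi\otimes\psi)=0$.
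\item Let $0<\varepsilon<\frac12$. For all split primes $\gp$ of norm $p\leq X$, with $O(X^{1-\varepsilon})$ exceptions, $L(\frac12,\Pi\otimes\psi)\neq0$ for every $\psi$ of conductor $\gp$ and finite order at least $p^{1/2+\varepsilon}$.
\end{enumerate}
\end{thm}

A unitary cuspidal representation $\pi$ of $\GL_{2n}(\A_\Q)$ is \emph{symplectic of weight $\mu$} if $L(s,\pi,\wedge^2)$ has a pole at $s=1$ and $\pi$ is cohomological for the highest weight $(\mu_1,\dots,\mu_n,-\mu_n,\dots,-\mu_1)$. Put $w=\sum\mu_i$. At an unramified prime $p$ let $a_p$ be $p^w$ times the eigenvalue of the Hecke operator of $\diag(p1_n,1_n)$. It is an algebraic integer, and $p$ is \emph{ordinary} if $a_p$ is coprime to $p$.

\begin{thm}\label{th:dir}
Suppose that either
\begin{enumerate}
\item[(a)] $\pi$ is positive with $r\geq2$, or
\item[(b)] $\pi$ is symplectic of weight $\mu$ with $\mu_n\geq2$, and its ordinary primes have positive lower density.
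\end{enumerate}
Then, for some $c_0>0$, we have $L(\frac12,\pi\otimes\psi)\neq0$ for all but $O(X^2(\log X)^{-c_0})$ of the $\asymp X^2$ primitive Dirichlet characters $\psi$ of conductor at most $X$.
\end{thm}

Theorem 1.1 of the preprint \cite{Ord} states that the primes with $p\nmid\tau(p)$ have lower density greater than $1/500$. We use it only for the following consequence.

\begin{cor}\label{co:delta}
For every odd $m$, $L(\frac12,\Sym^m\Delta\otimes\psi)\neq0$ for $100\%$ of the primitive Dirichlet characters $\psi$, ordered by conductor.
\end{cor}

Ring class characters form a thin subfamily, and for them the congruence leads to another central value. Here we obtain less: one non-zero value has to be given, and the conclusion is a lower bound $\gg p/\log\log p$ in a group of order $\asymp p$.

\begin{thm}\label{th:ring}
Let $\Pi$ be positive. Suppose that $L(\frac12,\Pi\otimes\chi)\neq0$ for one unramified character $\chi$ of $K$ with $\chi_\infty(z)=(z/\bar z)^m$, $m\geq1$. Then for every large split prime $p$ at least $\varphi(p-1)/(2m)$ characters $\psi$ of the ring class group of conductor $p$ satisfy $L(\frac12,\Pi\otimes\psi)\neq0$.
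\end{thm}

For $\Pi=\pi_K\otimes\xi_r$ the hypothesis holds when the branch through $\xi_r$ of the anticyclotomic $p$-adic $L$-function is non-zero, which Hsieh \cite{Hs} proved in many cases.

For modular forms, non-vanishing for characters of large order goes back to the Galois averages of Rohrlich \cite{Ro} and Chinta \cite{Ch}. For a general cuspidal representation over $\Q$, non-vanishing twists were found by Luo \cite{Lu} in degree $3$ and by Radziwi\l\l\ and Yang \cite{RY} in degree $4$, where the count is $X^2/\log^4X$. In arbitrary degree, Dimitrov, Januszewski and Raghuram \cite{DJR} and Januszewski \cite{Ja} treat conductors that are powers of one ordinary prime. The comparison with a non-central value is the idea of those papers, and part (b) of theorem \ref{th:dir} is the counterpart of \cite{DJR} for all conductors. The horizontal measures of \cite{KN,FN} use congruences at a prime dividing the order of $\psi$ and concern characters of fixed order. We know of no earlier result giving a positive proportion of all twists in unbounded degree.

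For positive $\Pi$ we need a formula for the critical values that is uniform in the conductor. We get it by restricting an Eisenstein cocycle to $\GL_n\times\GL_n$, which produces a Godement--Jacquet integral. The cocycle comes from the work of Sczech \cite{Sc} and Colmez \cite{Co}. The differential form representing it, and its evaluation by products of Kronecker series, are those of Bergeron, Charollois and Garc\'ia \cite{BCG}, who treat $n=1$. Kings and Sprang \cite{KS} give an algebraic theory, which is applied to Rankin--Selberg $p$-adic $L$-functions in \cite{EK}. We prove directly the version that we need. The congruences among Eisenstein series are in essence those of Katz \cite{Ka76}.

\subsection*{Notations and Conventions.}

The field $K$ has integers $\cO$, class number $h_K$ and discriminant $D$, with $\operatorname{Im}\sqrt D>0$. We take $\Qb\subset\C$. All $L$-functions are finite parts, and characters of $K$ or $\Q$ twist through the norm. Dirichlet characters are viewed as characters of $\A^\times/\Q^\times\R_+=\widehat\Z^\times$, and $\varphi$ is Euler's function. A Hecke character of $K$ has \emph{type} $(a,b)$ if $\chi_\infty(z)=z^a\bar z^{-b}$.

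We put $\ee(x)=e^{2\pi ix}$, also on $\A_f/\widehat\Z=\Q/\Z$. Fourier transforms over $\A_{K,f}$ use $\ee\circ\mathrm{Tr}_{K/\Q}$ and the measure giving the integral points volume $1$.

For an embedding $\iota:\Qb\to\C_p$, the relation $x\equiv_\iota y$ means $|\iota(x-y)|\leq|p|$. The Teichm\"uller character $\omega_\iota:\Z_p^\times\to\mu_{p-1}\subset\Qb$ is given by $\iota\omega_\iota(x)\equiv x\bmod p$. When $p$ splits in $K$, $\gp$ is the prime induced by $\iota$.

The \emph{size} $\sz$ of a finite family of algebraic numbers is the maximum of their least common denominator and of the absolute values of all their conjugates. The size of a Schwartz function is that of its values, and the size of a polynomial is that of its coefficients. Implied constants may depend on the fixed representation and on $\varepsilon$.

\section{Background}

\subsection{Values at CM points.}

Fix $\Omega\in\C^\times$ such that $\cE=\C/\Omega\cO$ has algebraic invariants $g_2,g_3$. Call $p\geq5$ \emph{good} if it splits in $K$ and this Weierstrass model has good reduction above $p$.

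Let $\delta=\frac1{2\pi i}(\frac{\partial}{\partial\tau}+\frac k{2iy})$ be the Maass operator in weight $k$, with $y=\operatorname{Im}\tau$. By a \emph{form} for a congruence group we mean an isobaric polynomial over $\Qb$ in iterated Maass derivatives of holomorphic modular forms for that group with algebraic Fourier coefficients. Its \emph{$q$-expansion} is obtained by replacing $\delta$ with $q\,d/dq$. For a basis $(w_1,w_2)$ of $\cO$ with $\operatorname{Im}(w_1/w_2)>0$ and a form $g$ of weight $k$, the number
$$
g[\cE]=(-2\pi i/\Omega w_2)^k\,g(w_1/w_2)
$$
is algebraic.

\begin{pro}[Katz]\label{pr:katz}
Let $p\nmid M$ be good and $w_2\in\bar\gp^2$. Let $g,g'$ be forms for $\Gamma(M)\cap\Gamma_1(p^2)$, possibly of different weights, whose $q$-expansions are $\equiv_\iota$ coefficient by coefficient. Then $g[\cE]\equiv_\iota0$ if and only if $g'[\cE]\equiv_\iota0$.
\end{pro}

Indeed, $\Omega w_2/p^2$ generates the connected group $\cE[\gp^2]$, so the level structure at $p$ is arithmetic. The $q$-expansion of $g$ is that of a generalized $p$-adic modular function, whose value at the trivialized curve is $\Omega_p^k\,\iota(g[\cE])$ for a unit $\Omega_p$. The $q$-expansion principle then applies. See \cite[Ch.~V, VIII]{Ka76}, \cite[\S2.6]{Ka78} and \cite[\S\S1.3, 2.2]{Mo}.

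\subsection{Zeta integrals.}\label{se:zeta}

Let $f$ be a matrix coefficient of an irreducible representation $\pi_v$ of $\GL_n$ over a non-archimedean local field, and let
$Z(s,\phi,f)=\int\phi(x)f(x)|\det x|^{s+(n-1)/2}d^\times x$. By \cite{GJ} we have $Z=L(s,\pi_v)f(1)$ for unramified data, and in general
$$
\frac{Z(1-s,\hat\phi,\check f)}{L(1-s,\check\pi_v)}=\epsilon(s,\pi_v)\frac{Z(s,\phi,f)}{L(s,\pi_v)},\qquad\check f(x)=f(x^{-1}).
$$
Let $\pi$ be unitary cuspidal. By \cite{JS} its local $L$-factors have no pole in $\operatorname{Re}s\geq\frac12$, its Satake parameters have absolute value strictly between $q_v^{-1/2}$ and $q_v^{1/2}$, and $L(s,\pi)\neq0$ for $\operatorname{Re}s>1$.

\section{Expansions and congruences}

\subsection{Smoothed Kronecker series}

Fix $N\geq1$ and split primes $\gl_1,\gl_2$ of $K$ above distinct rational primes.

\begin{dfn}\rm
A $\Qb$-valued Schwartz function $\phi$ on $\A_{K,f}^N$ is \emph{smoothed} if all coordinates are units at $\gl_1$ on the support of $\phi$, and all coordinates are units at $\gl_2$ on the support of $\hat\phi$. It has \emph{level} $M$ if it is supported on $M^{-1}\widehat\cO^N$ and invariant under $M\widehat\cO^N$.
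\end{dfn}

The conditions bear on each variable separately. Hence the smoothed functions of level $M$ form the $N$-th tensor power of the corresponding space in one variable.

\begin{lem}\label{le:decay}
Let $\phi$ be smoothed, $P$ a polynomial in $x$ and $\bar x$, and $C\geq1$. There is $c>0$ such that, for all $t_j>0$ and all hermitian forms $h$ with $C^{-1}\leq h(x)/\sum t_j|x_j|^2\leq C$,
$$
\sum_{x\in K^N}\phi(x)P(x)e^{-h(x)}\ll e^{-cT},\qquad T=\sum_j(t_j+t_j^{-1}).
$$
\end{lem}

\begin{proof}
The sum runs over points of a lattice with no zero coordinate, so it is $\ll T^{O(1)}e^{-c'\sum t_j}$. After Poisson summation the same argument gives $T^{O(1)}e^{-c'\sum1/t_j}$. Take the geometric mean of the two bounds.
\end{proof}

For a polynomial $R(\xi,\bar x)$ in $2N$ variables, homogeneous of bidegree $(a,b)$, put
\begin{gather*}
I(\phi,R)=\int_{\R_+^N}\sum_{x\in K^N}\phi(x)\,R\big((t_j\bar x_j)_j,\bar x\big)\prod_je^{-t_j|x_j|^2}\bar x_j\,dt_j,\\
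e(\phi,R)=(-2\pi i)^b\,\Omega^{-(a+b+N)}I(\phi,R).
\end{gather*}
Given a basis of $\cO$, let $\tilde\phi(m,u)=\int_{\A_f^N}\phi(mw_1+m'w_2)\ee(u\cdot m')\,dm'$. Call the basis \emph{adapted} to the level $M$ if $w_2$ is divisible by a sufficiently high power of $\gl_1\bar\gl_2$, in terms of $M$. Since $\mathrm{SL}_2(\Z)$ is dense in $\mathrm{SL}_2(\widehat\Z)$, adapted bases exist and can be subjected to congruence conditions at other primes.

\begin{pro}\label{pr:exp}
Let $\phi$ be smoothed, let $R$ have algebraic coefficients, and take an adapted basis. Then $e(\phi,R)=\cG[\cE]$ for a form $\cG$ of weight $a+b+N$ with $q$-expansion
\begin{equation}\label{eq:qexp}
\sum_{\substack{m,u\in\Q^N\\ m_ju_j>0\ \forall j}}\sgn(m_1\cdots m_N)\,\tilde\phi(m,u)\,R(u,-\sqrt D\,m)\,q^{m\cdot u}.
\end{equation}
\end{pro}

\begin{proof}
By multilinearity we may take $N=1$ and $R=\xi^a\bar x^b$. As $w_2$ is primitive, it is a unit at $\bar\gl_1$. A point of $\A_fw_2$ that is a unit at $\gl_1$ therefore has very negative valuation at $\bar\gl_1$, and $\phi$ vanishes on $\A_fw_2$. In the same way $\hat\phi$ vanishes on the annihilator $\A_f\bar w_2\sqrt D$ of this line. Thus
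\begin{equation}\label{eq:van}
\tilde\phi(0,u)=\tilde\phi(m,0)=0\qquad\text{for all }m,u.
\end{equation}
Consider the Eisenstein series of weight $a+b+1$
$$
\cG_{a,b}(\tau)=\frac{a!}{(-2\pi i)^{a+1}(\bar\tau-\tau)^b}\sum_{m,m'\in\Q}\phi(mw_1+m'w_2)\frac{(m\bar\tau+m')^b}{(m\tau+m')^{a+1}|m\tau+m'|^{2s}}\bigg|_{s=0}.
$$
Termwise differentiation gives $\delta\cG_{a,b}=\cG_{a+1,b+1}$. Apply Poisson summation in $m'$. By \eqref{eq:van} only terms with $mu\neq0$ occur, and their sum is entire in $s$. At $s=0$ the Fourier integral vanishes for $mu<0$. For $mu>0$ it is $-2\pi i\sgn(m)q^{mu}$ times the residue at $z=0$ of $(z-2imy)^bz^{-a-1}\ee(-uz)$. Hence
\begin{equation}\label{eq:full}
\cG_{a,b}=\sum_{mu>0}\sgn(m)\tilde\phi(m,u)\sum_j\binom aj\binom bj\frac{j!\,u^{a-j}m^{b-j}}{(-4\pi y)^j}\,q^{mu}.
\end{equation}
So $\cG_{a,0}$ and $\cG_{0,b}$ are holomorphic, and $\cG_{a,b}$ is a form.

Inserting $t^s$ in the integral gives $I(\phi,R)=a!\sum\phi(x)\bar x^bx^{-a-1}|x|^{-2s}|_{s=0}$. Since $w_1\bar w_2-\bar w_1w_2=\sqrt D$, this says $e(\phi,R)=(-\sqrt D)^b\cG_{a,b}[\cE]$.
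\end{proof}

\subsection{Sizes}

\begin{pro}\label{pr:size}
Let $\phi$ be smoothed of level $M\geq2$, let $R$ have algebraic coefficients, and put $k=a+b+N$. Then
$$
\sz e(\phi,R)\leq\sz(\phi)\sz(R)(kM)^{O(k)}.
$$
Moreover $e(\phi,R)$ lies in the field generated by the values of $\phi$ and the coefficients of $R$ over a number field that depends only on $M$.
\end{pro}

\begin{proof}
It suffices to write, for $N=1$, the number $\cG_{a,b}[\cE]$ as a linear form in the values of $\phi$ whose coefficients have size $(kM)^{O(k)}$ and lie in such a field, with one denominator for all $a+b<k$. Rescaling the variable multiplies this number by a power $M^{O(k)}$. So we may assume that $\phi$ is a function on $\cO/M\cO$.

Define $\phi^\dagger$ on $\cO/M\cO$ by $\widetilde{\phi^\dagger}(m,j/M)=\tilde\phi(j,m/M)$. It satisfies \eqref{eq:van}, and \eqref{eq:full} shows that $\cG_{a,b}(\phi)=M^{b-a}\cG_{b,a}(\phi^\dagger)$. So we may assume $b\leq a$. Then
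$$
\cG_{a,b}[\cE]=M^{b-a-1}\sum_{0\neq x\in\cO/M}\phi(x)\,(a-b)!\,(\delta^bE_{a-b+1})(\Omega x/M),
$$
where $E_j(z)=\sum_{\gamma\in\Omega\cO}(z+\gamma)^{-j}$, summed by Hecke's method, is regarded as a form at each division point.

Put $s_2=E_2-\wp$. We have $j!E_{j+1}=(-d/dz)^{j-1}\wp$ for $j\geq2$, and $\wp''=6\wp^2-g_2/2$. The identity $\delta E_1=E_3-E_1E_2$, its derivatives in $z$, and Ramanujan's equations show that $\delta$ sends each of $E_1,\wp,\wp',g_2,s_2$ to a rational polynomial in these five quantities, independent of the division point \cite[Ch.~VI]{We}. Hence $(a-b)!\,\delta^bE_{a-b+1}$ is a polynomial in them of degree at most $k$, with denominator dividing the $k$-th power of a fixed integer and coefficients bounded by $(2k)^{O(k)}$.

It remains to bound the values at the non-zero points $P\in\cE[M]$. The numbers $g_2,s_2$ are fixed and algebraic. Up to a fixed denominator $M^2\wp(P)$ and $M^3\wp'(P)$ are integral. Their conjugates are the same quantities on finitely many curves, so they are bounded by $M^{O(1)}$. Finally $E_1$ is odd and periodic, and
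$$
\big(E_1(P)+E_1(Q)-E_1(P+Q)\big)^2=\wp(P)+\wp(Q)+\wp(P+Q).
$$
If $P$ has order $d$, taking $Q=P,\dots,(d-2)P$ writes $dE_1(P)$ as a sum of $d-2$ such square roots. So the $E_1(P)$ also have size $M^{O(1)}$.
\end{proof}

\subsection{Congruences}

Let $p\nmid M\,\Nm(\gl_1\gl_2)$ be good, and let $\phi$ be smoothed of level $M$. Let $f,g$ be functions on $(\Z_p/p)^N$ with algebraic integer values, extended by zero to $\Q_p^N$. Define $\phi^{f,g}$ by replacing the component of $\phi$ at $\gp$ with the function $\check f$ whose Fourier transform is $f$, and the component at $\bar\gp$ with $g$.

\begin{pro}\label{pr:cong}
Let $\phi_i,f_i,g_i$ be finitely many such data. Let the polynomials $R_i$ have a common bidegree, and likewise the polynomials $R_i'$. Suppose that $\phi_i,R_i,R_i'$ are $\iota$-integral and that
$$
f_i(u)g_i(x)R_i(u,\bar x)\equiv_\iota R'_i(u,\bar x)\qquad\text{for all }u,x\in\cO^N,
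$$
where $f_i$ is evaluated at $\gp$ and $g_i$ at $\bar\gp$. If $\sum_ie(\phi_i^{f_i,g_i},R_i)=0$, then $\sum_ie(\phi_i,R'_i)\equiv_\iota0$.
\end{pro}

\begin{proof}
Choose an adapted basis with $w_1\in\gp^2$, $w_2\in\bar\gp^2$ and $w_2\equiv1\bmod\gp^2$. Then $\bar w_1\equiv-\sqrt D\bmod\gp$. The $p$-component of $\phi^{f,g}$ takes at $mw_1+m'w_2$ the value $\check f(m')g(w_1m)$, and is supported on $m\in\Z_p^N$, $m'\in p^{-1}\Z_p^N$. Such functions are invariant under $\Gamma_1(p^2)$, acting on any one of the variables. Hence the Eisenstein series in the proof of proposition \ref{pr:exp} belong to $\Gamma(M^2)\cap\Gamma_1(p^2)$.

Moreover $\widetilde{\phi^{f,g}}(m,u)=\tilde\phi(m,u)f(u)g(w_1m)$, where $\tilde\phi$ is $\iota$-integral and supported on $p$-integral $(m,u)$. The hypothesis with $x\equiv w_1m\bmod p$ shows that the expansions \eqref{eq:qexp} attached to the two sums are congruent. Apply proposition \ref{pr:katz}.
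\end{proof}

\section{Periods}

\subsection{The Godement--Jacquet period}

Let $\Pi$ be positive. Put $V=\mathrm M_n(F)$, of dimension $N=n^2[F:K]$ over $K$, with $\nu=\Nm_{F/K}\circ\det$ and $\langle\xi,v\rangle=\mathrm{Tr}_{F/K}\tr(\xi v)$. Put $G=\GL_n(F)$, $G_f=\GL_n(\A_{F,f})$ and $V_\infty=\mathrm M_n(\C)^\Sigma$. Let $\rho_0$ be the irreducible polynomial representation of $\GL_n(\C)^\Sigma$ with highest weight $\big(\frac12(k_{\sigma,i}-1)-(n-i)-r\big)_{\sigma,i}$, and let $W$ be the space of
$$
\rho=(\rho_0\nu^{r+n})^\vee\otimes\overline{\rho_0\nu^r}.
$$
Then $\Pi'=\Pi\otimes|\det|^{n/2}$ has the infinitesimal character of $W^\vee$.

Let $\cP\subset V_\infty$ be the cone of positive hermitian elements, on which $G$ acts by $A\mapsto\gamma A\gamma^*$. Put $\cP^1=\cP/\R_+$. For a neat open subgroup $U^0=\prod_\gl U^0_\gl$ of $\GL_n(\widehat\cO_F)$, the product being over the primes of $K$, the quotient $Y^0=G\backslash(\cP^1\times G_f)/U^0$ is an oriented manifold of dimension $N-1$.

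By \cite[\S3.5]{Cl} and \cite{Bo}, $\check\Pi'_f$ occurs in the limit over $U^0$ of the inner cohomology of $Y^0$ with coefficients in $W^\vee$. The Poincar\'e pairing on inner cohomology is perfect. So we can fix $U^0$ and closed, compactly supported forms $\alpha,\alpha'$ on $Y^0$, of complementary degrees and with values in $W^\vee$ and $W$, such that
$$
\mathbf m(x)=\int_{G\backslash(\cP^1\times G_f)}\alpha(B,gx^{-1})\wedge\alpha'(B,g)
$$
is a matrix coefficient of $\Pi'_f$ with $\mathbf m(1)\neq0$.

We make three more choices, in this order. First, in a smooth triangulation of $Y^0\times Y^0$ we take a finite $(N-1)$-cycle $Z$, with coefficients in $W^\vee\otimes W$, Poincar\'e dual to $\alpha\wedge\alpha'$. Second, we represent the components of $Y^0$ by elements of $G_f$ that are trivial at almost all primes. Third, we choose $\gl_1,\gl_2$ above rational primes unramified in $F$, at which $U^0$ is maximal and the representatives are trivial, with $\Nm\gl_2$ larger than the number of vertices of $Z$. Let $U\subset U^0$ consist of the elements $\equiv1\bmod\gl_1\gl_2$, and let $Y\to Y^0$ be the corresponding covering.

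Call a Hecke character $\chi$ of $K$ \emph{allowed} if its type $(a,b)\in\Z^2$ satisfies $a\geq b\geq-r$ and $a-b\neq1$. A \emph{test function} for $\chi$ is a Schwartz function $\phi=\bigotimes\phi_\gl$ on $V\otimes\A_f$ with components of the following kinds:
\begin{itemize}
\item[$(0)$] $\phi_\gl$ is the characteristic function of the integral matrices. This is permitted if $U_\gl$ is maximal and $\chi_\gl$ is unramified, and is required at almost all $\gl$.
\item[$(+)$] $\phi_\gl(x)=\chi_\gl^{-1}(\nu x)1_{U_\gl}(x)$. This is required at $\gl_1$.
\item[$(-)$] $\hat\phi_\gl(\xi)=\chi_\gl(\nu\xi)1_{U_\gl}(\xi)$. This is permitted if $U^0_\gl$ is maximal and $F/\Q$ is unramified above $\gl$, and is required at $\gl_2$.
\end{itemize}

For a positive hermitian form $h$ on $V_\infty$ and $v\in V$, define $\xi\in V_\infty$ by $\langle\xi,x\rangle=h(x,v)$ for all $x$. With $d\xi$ a constant holomorphic volume form on $V_\infty$, put
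$$
R_\chi=\nu(\xi)^{a+r}\,\overline{\nu(v)}^{\,b+r},\qquad
\Xi(v)=\big({}^t\rho_0(\xi)\otimes\overline{\rho_0(v)}\big)\,R_\chi\,e^{-\langle\xi,v\rangle}\,d\xi.
$$
This is an $\mathrm{End}(W)$-valued $N$-form on the cone of all $h$. It is closed, being the pull-back under $h\mapsto\xi$ of a holomorphic form of top degree. For $g,g'\in G_f$ let
$$
\Theta=\chi(\nu(g^{-1}g'))\sum_{v\in V}\phi(g^{-1}vg')\,\Xi(v).
$$
It is right invariant under $U\times U$. A pair $(\gamma,\gamma')\in G^2$ acts by $v\mapsto\gamma v\gamma'^{-1}$ and $\xi\mapsto\gamma'\xi\gamma^{-1}$, and multiplies $d\xi$ by $\nu(\gamma'\gamma^{-1})^n$. It follows that $(\gamma,\gamma')^*\Theta=\rho(\gamma)\Theta\rho(\gamma')^{-1}$.

Pull $\Theta$ back to $\cP^2/\R_+$ by $h(v)=\sum_\sigma\tr(v^*A^{-1}vB)$, so that $\xi=Bv^*A^{-1}$, and define
$$
J(s)=\int_{G^2\backslash(\cP^2/\R_+\times G_f^2)/U^2}\alpha(A,g)\wedge\Theta\wedge\alpha'(B,g')\;\big(\nu(BA^{-1})\,|\nu(g^{-1}g')|\big)^s.
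$$
The domain is an $\R_+$-bundle over $Y\times Y$. As $\phi(0)=\hat\phi(0)=0$, the form $\Theta$ decays exponentially at both ends of the fibres. So $J(s)$ is entire.

\begin{pro}\label{pr:GJ}
Let $\chi$ be allowed and $\phi$ a test function. Then $J(0)=0$ if and only if $L(\frac12,\Pi\otimes\chi)=0$. If $a-b\geq2$, then $J(0)\neq0$.
\end{pro}

\begin{proof}
Let $\operatorname{Re}s$ be large. The condition at $\gl_1$ forces $v\in G$. The sum over $v$ therefore unfolds the first quotient by $G$ and leaves the term $v=1$. For this term $\nu(BA^{-1})=\nu(\xi)$, and $\nu(\xi)^s\,\Xi(1)$ is still closed.

Put $x=g^{-1}g'$. The geodesic homotopy from $A$ to $B$ is $G$-equivariant. It gives $\alpha(A,g'x^{-1})-\alpha(B,g'x^{-1})=d\beta$, where for $B$ in a compact set $\beta$ grows at most like a fixed power of $\|A\|+\|A^{-1}\|$. For large $\operatorname{Re}s$ the factor $\nu(\xi)^se^{-\langle\xi,1\rangle}$ decays faster than any given such power. Since $\alpha'$ has compact support, Stokes' theorem allows us to replace $\alpha(A,\cdot)$ by $\alpha(B,\cdot)$.

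After conjugation by $B^{1/2}$ the integral over $A$ becomes
$$
\Gamma_\chi(s)=\int_{\cP}{}^t\rho_0(\xi)\,\nu(\xi)^{a+r+s}e^{-\langle\xi,1\rangle}d\xi.
$$
This commutes with the unitary group, so it is a scalar. It is holomorphic for $\operatorname{Re}s>-1$. Also $\Gamma_\chi(0)\neq0$, because $\tr\rho_0>0$ on $\cP$ and $d\xi$ restricts to a non-zero multiple of Lebesgue measure. Up to a non-zero constant,
$$
J(s)=\Gamma_\chi(s)\int_{G_f}\phi(x)\chi(\nu x)|\nu x|^s\,\mathbf m(x)\,dx.
$$
The function $\mathbf m$ is bi-invariant under $U$. By \S\ref{se:zeta} the last integral is a non-zero constant times
$$
\frac{L(s+\half,\Pi\otimes\chi)}{\prod_{(+)}L_\gl(s+\half,\Pi\otimes\chi)\ \prod_{(-)}\epsilon_\gl(s+\half,\Pi\otimes\chi)L_\gl(\half-s,\check\Pi\otimes\chi^{-1})}.
$$
The identity continues to $s=0$. Now $\chi$ is a unitary character times $|\cdot|^{(a-b)/2}$, and $(a-b)/2$ is either $0$ or at least $1$. At the primes of kind $(-)$ the representation $\Pi$ is unramified. The bounds in \S\ref{se:zeta} then show that the denominator is finite and non-zero at $s=0$, and that the numerator is non-zero if $a-b\geq2$.
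\end{proof}

\subsection{A finite formula}

\begin{pro}\label{pr:finite}
There are finitely many pairs $(g_i,g_i')\in G_f^2$, trivial at almost all primes, systems of $K$-coordinates on $V$, and complex polynomials $R_i$ of a common bidegree, with the following property. For every allowed $\chi$ and every test function $\phi$, the function $\phi_i(v)=\phi(g_i^{-1}vg_i')$ is smoothed in the $i$-th coordinates, and
$$
J(0)=\sum_i\chi(\nu_i)\,I(\phi_i,R_iR_\chi),\qquad\nu_i=\nu(g_i^{-1}g_i').
$$
Here $\xi$ is written in the dual coordinates.
\end{pro}

\begin{proof}
The integral of $\Theta$ along the fibres $\R_+$ is a closed $(N-1)$-form on $Y\times Y$. Up to sign, $J(0)$ is its integral over the inverse image of $Z$. Consider one component $\Gamma\backslash(\cP^1\times\cP^1)$. Represent it by $(g,g')$, where $g$ and $g'$ are chosen representatives multiplied by elements of $U^0_{\gl_1}U^0_{\gl_2}$. The group $\Gamma$ acts freely, and it acts trivially on matrices modulo $\gl_1\gl_2$.

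At $\gl_1$ the function $\phi(g^{-1}vg')$ is supported on one non-zero class $v_0\bmod\gl_1$. At $\gl_2$ its Fourier transform is supported on one non-zero class $u_0\bmod\gl_2$. These classes do not depend on $\chi$ or $\phi$. For each vertex $z$ of $Z$ choose $\lambda_z\in\mathrm M_n(\cO_F)$ such that
\begin{itemize}
\item $\langle\lambda_z,v_0\rangle\not\equiv0\bmod\gl_1$;
\item any $N$ members of the family formed by $u_0$ and the $\lambda_z$ are linearly independent modulo $\gl_2$.
\end{itemize}
For the second condition, when $N\geq2$, take distinct points on a rational normal curve through $u_0$. There are enough of them by the choice of $\gl_2$.

In each $\Gamma$-orbit of points of $\cP^1\times\cP^1$ above $z$, label one point by $\lambda_z$, and extend the labelling equivariantly. All labels above $z$ are congruent to $\lambda_z$ modulo $\gl_1\gl_2$. So the labels $\lambda_1,\dots,\lambda_N$ of the vertices of a lifted simplex $\sigma$ of $Z$ form a basis of $V$, and $\phi(g^{-1}vg')$ is smoothed in the coordinates $x_j=\langle\lambda_j,v\rangle$.

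For $y\in\sigma$ let $y_j$ be the barycentric coordinates. Let $h_y$ be the hermitian form attached to the representatives $A,B$ of $y$ with $\nu(A)=\nu(B)=1$. Pull $\Theta$ back under
$$
[0,\infty)^2\times\sigma\ni(t,t',y)\longmapsto t\,h_y+t'\sum_jy_j|x_j|^2.
$$
Apply lemma \ref{le:decay}, with $t_j=t+t'y_j$, to the coefficients of the pull-back and to their derivatives. It shows that the pull-back, extended by zero where the hermitian form degenerates, is a smooth, closed and rapidly decreasing form. Apply Stokes' theorem and sum over the simplices modulo $\Gamma$. The terms from $\partial\sigma$ cancel, because $Z$ is a cycle and the labelling is equivariant.

The faces $t'=0$ give $J(0)$. The face $t=0$ is the cone of forms $\sum t_j|x_j|^2$, on which $\xi=\sum t_j\bar x_j\lambda_j$. It contributes $\chi(\nu(g^{-1}g'))\,I(\phi(g^{-1}\cdot g'),RR_\chi)$, where $R$ is a fixed linear combination of the entries of ${}^t\rho_0(\xi)\otimes\overline{\rho_0(v)}$.
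\end{proof}

Write $R_i=\sum_\beta c_\beta R_{i\beta}$, with finitely many $c_\beta\in\C$ linearly independent over $\Qb$, and with $R_{i\beta}$ of the same bidegree and with algebraic integer coefficients. The numbers
$$
\cL_\beta(\chi,\phi)=\sum_i\chi(\nu_i)\,e(\phi_i,R_{i\beta}R_\chi)
$$
are algebraic, and the last two propositions give
\begin{equation}\label{eq:iff}
L(\half,\Pi\otimes\chi)=0\iff\cL_\beta(\chi,\phi)=0\ \text{ for all }\beta.
\end{equation}
Let $\phi_\chi$ be the test function that is of kind $(-)$ only at $\gl_2$ and of kind $(0)$ wherever permitted. Put $\cL_\beta(\chi)=\cL_\beta(\chi,\phi_\chi)$.

\subsection{Central $L$-values modulo $p$}

Fix a positive multiple $M_0$ of $6h_K\Nm(\gl_1\gl_2)$ and of the discriminant of $F$, with the following property. Every split $p\nmid M_0$ is good, and above $p$ the group $U$ is maximal, the $g_i,g_i'$ are trivial, and the coordinates of proposition \ref{pr:finite} identify $\mathrm M_n(\cO_F)\otimes\Z_p$ with $(\cO\otimes\Z_p)^N$. In this subsection $p\nmid M_0$ is split.

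\begin{lem}
Given $\iota$ and $(a,b)\in\Z^2$, there is a Hecke character $\eta$ of type $(a,b)$, unramified outside $p$, which is $\omega_\iota^{-a}$ on $\cO_\gp^\times$ and $\omega_\iota^b$ on $\cO_{\bar\gp}^\times$, and such that $\eta(t)\equiv_\iota1$ for all finite ideles $t$ trivial above $p$.
\end{lem}

\begin{proof}
The local conditions define a character of $\C^\times\widehat\cO^\times$ that is trivial on $\cO^\times$. Extend it to a Hecke character $\eta$. If $t$ generates a principal ideal, then $\iota\eta(t)\in1+p\Z_p$. As $p\nmid h_K$, in general $\iota\eta(t)\in\mu_{h_K}\times(1+p\Z_p)$. The first component is a character of the class group, and we divide $\eta$ by it.
\end{proof}

\begin{pro}\label{pr:central}
Let $\psi$ have finite order. Suppose that $\chi=\psi\eta$ is allowed and unramified above $p$, that $a\geq1$, and that $b=0$ or $b+r\geq1$. If $L(\frac12,\Pi\otimes\psi)=0$, then $\cL_\beta(\chi)\equiv_\iota0$ for all $\beta$.
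\end{pro}

\begin{proof}
The characters $\psi$ and $\chi$ agree on the units away from $p$. Let $\phi$ be the test function for $\psi$ that equals $\phi_\chi$ away from $p$, is of kind $(-)$ at $\gp$, and at $\bar\gp$ is of kind $(0)$ if $b=0$ and of kind $(+)$ otherwise. Then $\phi_i=(\phi_\chi)_i^{f,g}$. Here $f(\xi)$ is $\omega_\iota^a(\nu\xi)$ on the matrices invertible modulo $\gp$, and $0$ on the others. If $b=0$ then $g=1$. Otherwise $g(v)$ is $\omega_\iota^b(\nu v)$ on the matrices invertible modulo $\bar\gp$, and $0$ on the others.

The inequalities on $a$ and $b$ give, for all $p$-integral $\xi$ and $v$,
$$
f(\xi)\nu(\xi)^r\equiv_\iota\nu(\xi)^{a+r},\qquad g(v)\overline{\nu(v)}^{\,r}\equiv_\iota\overline{\nu(v)}^{\,b+r}.
$$
Thus $fgR_\psi\equiv_\iota R_\chi$. Also $\psi(\nu_i)\equiv_\iota\chi(\nu_i)$. By \eqref{eq:iff} we have $\cL_\beta(\psi,\phi)=0$, and proposition \ref{pr:cong} applies.
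\end{proof}

\begin{cor}\label{co:A}
Let $a\geq2$ and $b=0$, or let $(a,b)=(1,-1)$ and $r\geq2$. Let $\theta$ be a character of $\widehat\cO^\times$ of conductor $\gf$. There is an algebraic integer $\cA(a,b,\theta)\neq0$ with
$$
\log\sz\cA(a,b,\theta)\ll a\log(2a\Nm\gf)
$$
and with the following property. Let $p\nmid M_0\Nm\gf$ split. Let $\psi$ have finite order and restrict on $\widehat\cO^\times$ to the product of $\theta$, of $\omega_\iota^a$ at $\gp$ and of $\omega_\iota^{-b}$ at $\bar\gp$. If $L(\frac12,\Pi\otimes\psi)=0$, then $\cA(a,b,\theta)\equiv_\iota0$. Moreover the degree of $\cA(a,0,1)$ is bounded independently of $a$.
\end{cor}

\begin{proof}
At most $h_K$ characters $\chi$ of type $(a,b)$ restrict to $\theta$. For each of them, proposition \ref{pr:GJ} provides $\beta$ with $\cL_\beta(\chi)\neq0$. Let $\cA$ be the product of these numbers, each multiplied by its denominator. Since $\psi\eta$ is one of the $\chi$, the divisibility follows from proposition \ref{pr:central}.

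The functions $(\phi_\chi)_i$ have level $O(\Nm\gf)$ and size $(2\Nm\gf)^{O(1)}$. The polynomials $R_{i\beta}R_\chi$ have size $e^{O(a)}$ and coefficients in a fixed number field. Finally $\chi(\nu_i)^{h_K}$ is a value of $\theta$ times $y_i^{-a}\bar y_i^{\,b}$, for fixed $y_i\in K^\times$. Proposition \ref{pr:size} gives the bounds for the size and the degree.
\end{proof}

\subsection{Dirichlet twists}

\begin{pro}\label{pr:D}
Let $\pi$ be as in theorem \ref{th:dir}. There is a set $\mathbf P$ of primes of positive lower density, and for each primitive Dirichlet character $\chi$ of conductor $c$ an algebraic integer $\cA(\chi)\neq0$ of size $(2c)^{O(1)}$, such that for $p\in\mathbf P$, $p\nmid c$, and every $\iota$,
$$
L(\half,\pi\otimes\chi\omega_\iota)=0\ \Longrightarrow\ \cA(\chi)\equiv_\iota0.
$$
\end{pro}

In case (a) this is corollary \ref{co:A} with $(a,b)=(1,-1)$, and $\mathbf P$ consists of the split primes not dividing $M_0$. The rest of this subsection treats case (b), with new notation.

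Let $G=\GL_{2n}$, $H=\GL_n\times\GL_n$, $\nu(h)=\det h_1/\det h_2$ and $u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. Let $V$ be the rational representation of weight $\mu$, and $V_\Z$ a lattice stable under the group scheme $G$. For $|j|\leq\mu_n$, the group $H$ acts through $\nu^{-j}$ on a unique line $\Q v_j\subset V$ \cite[\S6.3]{GR}. We take $v_j\in V_\Z$.

For neat $U\subset G(\widehat\Z)$ put $Y_U=G(\Q)\backslash G(\A)/\R_+\mathrm{SO}_{2n}U$. The local system $V_\Z$ has fibre $V\cap g_fV_{\widehat\Z}$ at $g$. Let $g\in G(\A_f)$, let $\psi$ be a Dirichlet character, and let $U_H\subset H(\A_f)\cap gUg^{-1}$ be an open subgroup on which $\psi\circ\nu$ is trivial. The map $h\mapsto hg$ from $H(\Q)\backslash H(\A)/\R_+\mathrm{SO}_n^2U_H$ to $Y_U$ is proper. Together with the section
\begin{equation}\label{eq:sec}
h\mapsto\psi(\nu h)\,|\nu h_f|^j\sgn(\nu h_\infty)^j\,v_j
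\end{equation}
it defines a Borel--Moore cycle $C(g,U_H,\psi,j)$ of dimension $n^2+n-1$.

We quote the following from \cite{FJ}, \cite[\S6]{GR} and \cite{Su}; see also \cite[\S4]{DJR}. The representation $\pi_f$ has a Shalika model, whose functions satisfy $S(u(x)\diag(y,y)g)=\ee(\tr x)S(g)$. The integral
$$
\zeta(s,S,\psi)=\int_{\GL_n(\A_f)}S(\diag(y,1))\,\psi(\det y)|\det y|^{s-1/2}\,dy
$$
continues to an entire multiple of $L(s,\pi\otimes\psi)$, and for normalized unramified data its local factor is the $L$-factor. For each sign $\pm$ there is a $G(\A_f)$-equivariant map $S\mapsto\alpha_S^\pm$ to $\varinjlim H_c^{n^2+n-1}(Y_U,V^\vee_\C)$ such that, for $U$-fixed $S$,
\begin{equation}\label{eq:FJ}
\langle\alpha^\pm_S,C(g,U_H,\psi,j)\rangle=c^\pm(j,\psi_\infty)\operatorname{vol}(U_H)^{-1}\zeta(\half+j,gS,\psi).
\end{equation}
For given $j$ and $\psi_\infty$, one of the two constants $c^\pm(j,\psi_\infty)$ is non-zero.

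Let $\mathrm{pr}$ be the projection of $V$ on the weight space where $\diag(t1_n,1_n)$ acts by its highest power $t^w$. Put $f_j(k)=\mathrm{pr}(k^{-1}v_j)$. Let $d_1(k)$ and $d_2(k)$ be the determinants of the upper right and lower right $n\times n$ blocks of $k$.

\begin{lem}\label{le:branch}
The vectors $v_0,v_1\in V_\Z$ can be chosen so that $f_1(u(1))=f_0(u(1))$. Moreover $d_1d_2$ divides $f_1$ over $\Z[G]$.
\end{lem}

\begin{proof}
Let $P^-$ be the lower block triangular subgroup. If $p^-\in P^-$ has Levi part $l$, then $f_j(hkp^-)=\nu(h)^jl^{-1}f_j(k)$. The set $Hu(1)P^-$ is the dense set $d_1d_2\neq0$. Since $V$ is irreducible, it follows that $f_j(u(1))\neq0$. This vector is fixed by the diagonal $\GL_n$. The image of $\mathrm{pr}$ is an irreducible $H$-module, so these fixed vectors form a line.

We can therefore scale $v_0,v_1,v_2$, which exist because $\mu_n\geq2$, so that the three $f_j(u(1))$ coincide. Then $f_j=(d_1/d_2)^jf_0$, that is, $d_2f_1=d_1f_0$ and $d_1f_1=d_2f_2$. As $d_1$ and $d_2$ are non-associate primes of $\Z[G]$, both divide $f_1$.
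\end{proof}

\begin{proof}[Proof of proposition \ref{pr:D} in case (b)]
Fix a pure tensor $S$ with $S(1)\neq0$. By averaging we may assume that it is fixed by $u(\mathrm M_n(\widehat\Z))$, so that $S(\diag(y,1))$ is supported on integral $y$. Let $S$ be fixed by the principal congruence subgroup $U$ of level $M_0\geq3$. Let $\mathbf P$ be the set of ordinary $p\nmid M_0$. Write $\alpha_S^\pm=\sum_\beta c_\beta^\pm\alpha^\pm_\beta$, with the $c^\pm_\beta$ linearly independent over $\Qb$ for each sign, and with $\alpha_\beta^\pm$ coming from $H_c^*(Y_U,V_\Z^\vee)\otimes\overline\Z$.

Put $Q=M_0c$ and let $U_H$ be principal of level $M_0Q$. Let $u_x$ be $u(x/Q)$ at the primes dividing $Q$ and $1$ elsewhere, and put
$$
C_\chi=\sum_{x\in\mathrm M_n(\Z)\bmod Q}\ee(-\tr x/Q)\,C(u_x,U_H,\chi,1).
$$
We have $S(\diag(y,1)u(x))=\ee(\tr yx)S(\diag(y,1))$. So the sum over $x$ restricts the zeta integral to $y\equiv1\bmod Q$. By \eqref{eq:FJ}, for one sign $\langle\alpha_S^\pm,C_\chi\rangle$ is a non-zero multiple of the partial $L$-value $L^Q(\frac32,\pi\otimes\chi)$, which is not zero. Hence for one $\alpha=\alpha_\beta^\pm$,
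$$
\cA(\chi)=Q^{2w}\langle\alpha,C_\chi\rangle\neq0.
$$

\emph{Integrality.} At each prime $\ell$, the element $h_\ell^{-1}$ takes the section \eqref{eq:sec} to a unit times $v_j$. Also $Q^{2w}u_x^{-1}$ preserves $V_{\widehat\Z}$, since $u(x)$ acts by a polynomial in $x$ of degree at most $2w$. So $\cA(\chi)$ is an algebraic integer.

\emph{Size.} A conjugate of $\cA(\chi)$ is a sum of the same shape, with conjugate roots of unity and with one of finitely many classes. Represent these classes by compactly supported forms. Each term is then $Q^{O(1)}$ times the integral over $\R_+H(\Q)\backslash H(\A)$ of $|\nu h|$ times a bounded function, which vanishes unless $hu_x$ lies in a fixed compact set modulo $\R_+G(\Q)$. The lattice defined by $hu_x$ is commensurable, with indices $Q^{O(1)}$, to the orthogonal sum of the lattices of $h_1$ and $h_2$. By Mahler's criterion $Q^{-O(1)}\leq|\nu h|\leq Q^{O(1)}$ on the support. This region has volume $O(\log Q)$, so the size is $Q^{O(1)}$.

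\emph{Congruence.} Let $p\in\mathbf P$, $p\nmid c$. Put $K_p=G(\Z_p)$ and $t=\diag(p1_n,1_n)\in G(\Q_p)$. Let $g=kt$, with $k\in K_p$, run over representatives of $H(\Z_p)\backslash K_ptK_p/K_p$. Let $U_g$ be the stabilizer of $gK_p$ in $U_H$. Grouping the cosets of the Hecke operator into orbits and using \eqref{eq:FJ}, we get
$$
a_p\langle\alpha,C(u_x,U_H,\chi,1)\rangle=\sum_gp^w\langle\alpha,C(u_xg,U_g,\chi,1)\rangle.
$$
This holds first for $\alpha_S^\pm$, and then for $\alpha$ by the independence of the $c^\pm_\beta$.

Put $\varepsilon_p(y)=|y_f|\sgn(y_\infty)y_p\in\Z_p^\times$ for an idele $y$. Trivialize the lattice at $p$ by $(h_pg)^{-1}$. The section of the term $g$, multiplied by $p^w$, becomes
$$
\chi(\nu h)\varepsilon_p(\nu h)\,p^wt^{-1}k^{-1}v_1\equiv\chi(\nu h)\varepsilon_p(\nu h)f_1(k)\pmod p.
$$
By lemma \ref{le:branch} this vanishes modulo $p$ unless $d_1(k)d_2(k)$ is a unit. As $K_ptK_p/K_p=G(\mathbb F_p)/P^-(\mathbb F_p)$, only the orbit of $g=u(1)t$ remains. For this orbit $U_g$ is defined by $h_1\equiv h_2\bmod p$, so $\omega_\iota\circ\nu$ is trivial on it. Since $\varepsilon_p\equiv\iota\omega_\iota$ and $f_1(u(1))=f_0(u(1))$, the section is congruent to that of $p^wC(u_xg,U_g,\chi\omega_\iota,0)$.

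If $L(\frac12,\pi\otimes\chi\omega_\iota)=0$, the last cycle pairs to zero with $\alpha_S^\pm$ by \eqref{eq:FJ}, and hence with $\alpha$. Therefore $a_p\cA(\chi)\equiv_\iota0$, and $\iota(a_p)$ is a unit.
\end{proof}

\section{Non-vanishing}

Give the set of embeddings $\iota:\Qb\to\C_p$ its Galois-invariant probability measure. For an algebraic integer $\cA\neq0$, let $\varrho_p(\cA)$ be the measure of the set of $\iota$ with $\cA\equiv_\iota0$. If $\cA$ has degree $d$, then $p^{d\varrho_p(\cA)}$ divides its norm. Hence
\begin{equation}\label{eq:prod}
\sum_p\varrho_p(\cA)\log p\leq\log\sz\cA.
\end{equation}

\subsection{Proof of theorem \ref{th:main}}

Call $\psi$ \emph{bad} if $L(\frac12,\Pi\otimes\psi)=0$. Fix a character $\theta$ of $\widehat\cO^\times$ of conductor $\gf$, and put $P=X/\Nm\gf$. We first count the bad $\psi$ that restrict to $\theta\theta'$, where $\theta'$ is a character of $(\cO/\gp)^\times$ and $\gp$ is split of norm $p\leq P$, with $p\nmid M_0\Nm\gf$. Each $\theta'$ accounts for at most $h_K$ characters $\psi$. Write the order of $\theta'$ as $(p-1)/m$. The pairs $(\gp,\theta')$ with $m>\sqrt P$ number
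$$
\ll\sum_{m>\sqrt P}(P/m)^2\ll P^{3/2}.
$$

Let $m\leq\sqrt P$. Let $j_+$ and $j_-$ be the least split prime and the least inert prime not dividing $p-1$. By the prime number theorem in progressions, $2\leq j_\pm\ll\log X$. The group $\mathrm{Gal}(\Qb/K)$ has one or two orbits on the characters of order $(p-1)/m$. If it has two, then $\omega_\iota^{mj_+}$ and $\omega_\iota^{mj_-}$ lie in different orbits. The embeddings inducing $\gp$ form one orbit of this group, of measure $\frac12$. As $\iota$ runs over them, $\omega_\iota^{mj_\pm}$ is uniformly distributed in its orbit. By corollary \ref{co:A}, the number of $\theta'$ of order $(p-1)/m$ that come from a bad $\psi$ is therefore at most
$$
\frac{2P}m\sum_\pm\varrho_p\big(\cA(mj_\pm,0,\theta)\big).
$$
By \eqref{eq:prod} the sum of this over $\gp$ is
$$
\ll\frac Pm\sum_{2\leq j\ll\log X}mj\log X\ll P\log^3X.
$$
Summing over $m$, the count for $\theta$ is $O(P^{3/2}\log^3X)$.

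Put $y=e^{\sqrt{\log X}}$, which exceeds $M_0$ for large $X$. Suppose that a prime $p>y$ divides the norm of the conductor of a bad $\psi$ exactly once. Then $\psi$ was counted above, for some $\theta$ with $\Nm\gf\leq X/y$. The number of such $\psi$ is
$$
\ll\sum_{\Nm\gf\leq X/y}\Nm\gf\,(X/\Nm\gf)^{3/2}\log^3X\ll X^2y^{-1/2}\log^3X.
$$
For the other conductors, the norm either has no prime factor above $y$ or is divisible by the square of one. There are $O(Xy^{-1/2})$ such integers up to $X$ \cite[\S III.5.1]{Te}. By Cauchy's inequality and the mean square of the divisor function, they are the norms of $O(Xy^{-1/4}\log^{3/2}X)$ ideals. Each of these is the conductor of $O(X)$ characters. This proves part 1.

For part 2, let $\psi$ be bad, of conductor $\gp$ with $p\nmid M_0$, and of order at least $p^{1/2+\varepsilon}$. Then $\theta=1$ and $m\leq h_KX^{1/2-\varepsilon}$. As above, $\theta'=\omega_\iota^a$ for some $\iota$ inducing $\gp$ and some $a$ with $2\leq a\ll X^{1/2-\varepsilon}\log X$. So $p$ divides the norm of $\cA(a,0,1)$. This number has bounded degree, so its norm has $O(a\log a)$ prime factors. The total over $a$ is $O(X^{1-2\varepsilon}\log^3X)$. \qed

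\subsection{Proof of theorem \ref{th:dir} and corollary \ref{co:delta}}

Put $y=\log^2X$. Say that $p$ is \emph{useful} for $\psi$ if $p\in\mathbf P$, $p>y$, $p$ divides the conductor exactly once, and the $p$-component of $\psi$ has order $p-1$. As $\iota$ varies, $\omega_\iota$ is uniformly distributed among the characters modulo $p$ of order $p-1$. Fix $\chi$ of conductor $c$ prime to $p$. By proposition \ref{pr:D}, at most $p\,\varrho_p(\cA(\chi))$ of these characters $\theta'$ have $L(\frac12,\pi\otimes\chi\theta')=0$. By \eqref{eq:prod}, the number of $\psi$ with a useful prime and with vanishing central value is
$$
\ll\sum_{c\leq X/y}c\cdot\frac Xc\,\log X\ll\frac{X^2}{\log X}.
$$

The characters of conductor $c$ with no useful prime number at most $c\,g(c)$. Here $g$ is multiplicative, $g(p)=1-\varphi(p-1)/p$ for $p\in\mathbf P$ with $p>y$, and $g=1$ at all other prime powers. The standard bound for non-negative multiplicative functions \cite[\S III.3]{Te} gives
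$$
\sum_{c\leq X}c\,g(c)\ll X^2\exp\Big(-\sum_{p\in\mathbf P,\ y<p\leq X}\frac{\varphi(p-1)}{p^2}\Big).
$$
Over these primes $\sum1/p\gg\log\log X$, while $\sum1/\varphi(p-1)\ll\log\log X$ by the Brun--Titchmarsh inequality. By Cauchy's inequality the sum in the exponential is $\gg\log\log X$. This proves the theorem.

By \cite{NT} all symmetric powers of $\Delta$ are cuspidal automorphic. The exterior square of $\pi=\Sym^{2n-1}\Delta$ is the sum of the $\Sym^{4i}\Delta$ with $0\leq i<n$, so its $L$-function has a pole at $s=1$. The weight of $\pi$ is $\mu_i=5(2n-2i+1)$, so $\mu_n=5$ and $w=5n^2$. The integer $a_p$ is $p^{11n^2/2}$ times the $n$-th elementary symmetric function of the Satake parameters. If $p\nmid\tau(p)$, one term of this sum is the $n^2$-th power of the unit root of $T^2-\tau(p)T+p^{11}$, and the other terms are divisible by $p$. So $p$ is ordinary for $\pi$, and the corollary follows from \cite{Ord}. \qed

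\subsection{Proof of theorem \ref{th:ring}}

The character $\chi$ is allowed, of type $(m,m)$. By \eqref{eq:iff} some $\cL_\beta(\chi)$ is non-zero, so for large $p$ it is a unit under every $\iota$. Put $\psi=\chi\eta^{-1}$, with $\eta$ of type $(m,m)$ attached to $\iota$. Then $\psi$ is trivial on $\C^\times$ and on $(\widehat\Z+p\widehat\cO)^\times$, so it is a character of the ring class group of conductor $p$. By proposition \ref{pr:central}, $L(\frac12,\Pi\otimes\psi)\neq0$. The restriction of $\psi$ to $\cO_\gp^\times$ is $\omega_\iota^m$. As $\iota$ runs over the embeddings inducing $\gp$, it takes at least $\frac12\varphi\big((p-1)/\gcd(m,p-1)\big)\geq\varphi(p-1)/(2m)$ values. \qed

\begin{thebibliography}{99}\small

\bibitem{BCG} N. Bergeron, P. Charollois, L. Garc\'ia, \emph{Eisenstein cohomology classes for $\GL_N$ over imaginary quadratic fields}, arXiv:2107.01992.
\bibitem{Bo} A. Borel, \emph{Stable real cohomology of arithmetic groups II}, in Manifolds and Lie groups, Birkh\"auser, 1981.
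\bibitem{Ch} G. Chinta, \emph{Analytic ranks of elliptic curves over cyclotomic fields}, J. reine angew. Math. 544 (2002).
\bibitem{Cl} L. Clozel, \emph{Motifs et formes automorphes}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.
\bibitem{Co} P. Colmez, \emph{Alg\'ebricit\'e des valeurs sp\'eciales de fonctions $L$}, Invent. Math. 95 (1989).
\bibitem{DJR} M. Dimitrov, F. Januszewski, A. Raghuram, \emph{$L$-functions of $\GL_{2n}$: $p$-adic properties and non-vanishing of twists}, Compos. Math. 156 (2020).
\bibitem{FN} M. Fischer, A. Nordentoft, \emph{Diophantine rank stability and non-vanishing of $L$-functions}, arXiv:2606.31646.
\bibitem{FJ} S. Friedberg, H. Jacquet, \emph{Linear periods}, J. reine angew. Math. 443 (1993).
\bibitem{GJ} R. Godement, H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. 260, 1972.
\bibitem{GR} H. Grobner, A. Raghuram, \emph{On the arithmetic of Shalika models and the critical values of $L$-functions for $\GL_{2n}$}, Amer. J. Math. 136 (2014).
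\bibitem{Hs} M.-L. Hsieh, \emph{Special values of anticyclotomic Rankin--Selberg $L$-functions}, Doc. Math. 19 (2014).
\bibitem{JS} H. Jacquet, J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).
\bibitem{Ja} F. Januszewski, \emph{Non-abelian $p$-adic Rankin--Selberg $L$-functions and non-vanishing of central $L$-values}, arXiv:1708.02616.
\bibitem{Ka76} N. Katz, \emph{$p$-adic interpolation of real analytic Eisenstein series}, Ann. of Math. 104 (1976).
\bibitem{Ka78} N. Katz, \emph{$p$-adic $L$-functions for CM fields}, Invent. Math. 49 (1978).
\bibitem{KS} G. Kings, J. Sprang, \emph{Eisenstein--Kronecker classes, integrality of critical values of Hecke $L$-functions and $p$-adic interpolation}, Ann. of Math. (2025).
\bibitem{KN} D. Kriz, A. Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, arXiv:2310.20678.
\bibitem{Lu} W. Luo, \emph{Nonvanishing of $L$-functions for $\GL(n,\mathbf A_{\mathbf Q})$}, Duke Math. J. 128 (2005).
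\bibitem{Mo} A. Mori, \emph{Power series expansions of modular forms and $p$-adic interpolation of the square roots of Rankin--Selberg special values}, arXiv preprint, October 2019.
\bibitem{NT} J. Newton, J. Thorne, \emph{Symmetric power functoriality for holomorphic modular forms}, Publ. Math. IH\'ES 134 (2021).
\bibitem{RY} M. Radziwi\l\l, L. Yang, \emph{Non-vanishing of twists of $\GL_4(\A_\Q)$ $L$-functions}, arXiv:2304.09171.
\bibitem{Ro} D. Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. 75 (1984).
\bibitem{Sc} R. Sczech, \emph{Eisenstein group cocycles for $\GL_n$ and values of $L$-functions}, Invent. Math. 113 (1993).
\bibitem{Su} B. Sun, \emph{Cohomologically induced distinguished representations and cohomological test vectors}, Duke Math. J. 168 (2019).
\bibitem{Te} G. Tenenbaum, \emph{Introduction to analytic and probabilistic number theory}, 3rd ed., AMS, 2015.
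\bibitem{We} A. Weil, \emph{Elliptic functions according to Eisenstein and Kronecker}, Springer, 1976.
\bibitem{Ord} \emph{A positive proportion of primes are ordinary for Ramanujan's discriminant}, preprint, arXiv:2612.16169.
\bibitem{EK} \emph{Eisenstein--Kronecker classes and $p$-adic Rankin--Selberg $L$-functions}, preprint, arXiv:2612.50575.

\end{thebibliography}

\end{document}
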